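\documentclass[oneside,leqno,11pt]{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amssymb,mathpazo}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ti}{\mathbf i}
\newcommand{\tO}{\mathbf o}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{claim}{Claim}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

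\title[Torsion-free abelian groups of rank two]{The classification of
torsion-free abelian groups of rank two: Haar measure is the only obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isomorphism, or equivalently quasi-isomorphism, is measure hyperfinite on a
Borel class of torsion-free abelian groups of rank two exactly when the class
is Haar null in every infinite $SL_2(\widehat\ZZ)$-orbit. Consequently, once
distinct inner and outer types are fixed, each of the two classification
problems is an immediate successor of Baer's rank one problem under measure
reducibility.
\end{abstract}

\maketitle

\section{Introduction}

This paper locates the boundary between the classifiable and the
unclassifiable among torsion-free abelian groups of rank two. Baer
\cite{baer} classified the groups of rank $1$ by their types, and Hjorth
\cite{hjorth} showed that invariants of this kind cannot classify the groups
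of rank $2$. After work of Adams and Kechris \cite{AK}, Thomas
\cite{thomas} proved that every increase in the rank makes the problem
harder. Many further separations followed. The problem depends on the set of
primes at which the groups are local \cite{HT,slocal}, and Coskey
\cite{coskey} found that in rank at least $3$, isomorphism and
quasi-isomorphism of $p$-local groups have incomparable complexity.

Results of this kind are proved by putting an invariant measure on a
profinite space of groups and showing that a random group is hard to
classify. They say nothing about classes which are null for these measures.
In particular they do not say which classes of rank $2$ groups \emph{can} be
classified by Baer's invariants, or what lies between rank $1$ and rank $2$.
We answer both questions at the level of measure reducibility. The answer to
the first is that the known measures are the only obstruction.

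Some terminology is needed to make this precise. Let $R(2)$ be the standard
Borel space of rank $2$ subgroups of $\QQ^2$. Isomorphism $\cong$ on $R(2)$ is
the orbit relation of $GL_2(\QQ)$. We write $A\sim B$, and call $A,B$
\emph{quasi-isomorphic}, if $gA$ is commensurable with $B$ for some
$g\in GL_2(\QQ)$. Both are countable Borel equivalence relations. For such
relations $E,F$ on spaces $X,Y$, we write $E\leq_BF$ if some Borel map
$f:X\to Y$ satisfies $x\mathrel Ex'\Leftrightarrow f(x)\mathrel Ff(x')$. We
write $E\leq_MF$, and say that $E$ is \emph{measure reducible} to $F$, if
for \emph{every} Borel probability measure on $X$ there is a conull Borel set
$X_0$ with $E|X_0\leq_BF$. The rank $1$ problem is Borel bireducible with the
relation $E_0$ of eventual equality on $2^\NN$. The relation $E$ is
\emph{hyperfinite} if $E\leq_BE_0$, and \emph{measure hyperfinite} if
$E\leq_ME_0$. So measure hyperfiniteness says that however the objects are
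sampled, Baer's types can serve almost surely as complete invariants.

Next we describe the measures. For $A\in R(2)$ let $I(A)$ be the largest, and
$O(A)$ the smallest, subgroup of $\QQ$ such that
\[I(A)\oplus I(A)\;\leq\;A\;\leq\;O(A)\oplus O(A).\]
The isomorphism types of $I(A)$ and $O(A)$ are the classical \emph{inner} and
\emph{outer types} of $A$; see \cite[\S1]{arnold}. For $0\ne I\leq O\leq\QQ$
we call
\[\Omega(I,O)=\{A\in R(2):I(A)=I,\ O(A)=O\}\]
a \emph{block}. The blocks are the orbits of an action of the compact group
$SL_2(\widehat\ZZ)$, so each has a Haar probability measure. For example, a
Haar random member of $\Omega(\ZZ,O)$ is obtained by choosing the primary
components of $A/\ZZ^2$ independently and uniformly among the subgroups of
$(\QQ/\ZZ)^2$ of the right isomorphism type. A Borel set $\cC\subset R(2)$ is
\emph{negligible} if it is Haar null in every infinite block.

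\begin{thma}
For a Borel set $\cC\subset R(2)$, the following are equivalent.
\begin{enumerate}
\item Isomorphism on $\cC$ is measure hyperfinite.
\item Quasi-isomorphism on $\cC$ is measure hyperfinite.
\item $\cC$ is negligible.
\end{enumerate}
\end{thma}

The implication from (a) to (c) is essentially Hjorth's argument. The new
content is the converse. It is a rigidity theorem for arbitrary measures, with
no hypothesis of invariance, dimension or entropy.

For types $\ti\leq\tO$, let $R_{\ti,\tO}$ be the set of $A\in R(2)$ with inner
type $\ti$ and outer type $\tO$. If $\ti=\tO$, this is one isomorphism class.
In every other case it turns out to be a minimal unclassifiable class. Call
$E$ a \emph{successor} of $E_0$ if $E_0\leq_ME$, $E\not\leq_ME_0$, and every
countable Borel equivalence relation $F\leq_ME$ satisfies $F\leq_ME_0$ or
$E\leq_MF$.

\begin{thmb}
If $\ti<\tO$, then isomorphism and quasi-isomorphism on $R_{\ti,\tO}$ are both
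successors of $E_0$. In particular, for every prime $p$, isomorphism of
$p$-local torsion-free abelian groups of rank $2$ is a successor of $E_0$.
\end{thmb}

These problems form a basis for the unclassifiable problems below rank $2$.

\begin{thmc}
Let $E$ be isomorphism or quasi-isomorphism on $R(2)$, and let $F\leq_ME$ be a
countable Borel equivalence relation. Then either $F\leq_ME_0$, or
$E|R_{\ti,\tO}\leq_MF$ for some types $\ti<\tO$.
\end{thmc}

Successors of $E_0$ were studied by Conley and Miller \cite{CM}, who related
them to uniqueness of the non-hyperfinite measure class and left their
existence open. Greb\'\i k and Lutz \cite{GL} proposed to reach them through
lossless expansion, and the idea that expansion should make null sets measure
hyperfinite is theirs. Spectral gap was used to separate orbit relations on
$p$-adic projective lines by Ioana \cite{ioana}.

We do not prove lossless expansion. We use instead a version of the expansion
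theorem of Bourgain and Varj\'u \cite{BV} in which the gap is uniform over the
generating measure (Theorem~\ref{thm_expansion}). It is an adelic counterpart
of the restricted spectral gap of \cite{BISG}. The link with Theorem A is as
follows. A class which is not measure hyperfinite carries a reversible random
walk with spectral radius less than $1$. The steps of this walk depend
measurably on the current group, but reversibility forces the first $n$ steps
to be independent of the starting point up to a factor $e^{o(n)}$. If the class
is null, this yields an ordinary random walk on an arithmetic group which
expands too slowly modulo infinitely many integers.

Theorem A is special to rank $2$. The groups $A\oplus\ZZ_{(p)}$, with $A$ a
$p$-local group of rank $2$, already show that its literal analogue fails in
rank $3$. We also leave open the following question. A positive answer would
give Theorems B and C for Borel reducibility.

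\begin{question}
Are isomorphism and quasi-isomorphism hyperfinite on every negligible set?
\end{question}

The plan of the paper is this. Section 2 describes the blocks and reduces the
problem to a single block. Section 3 proves a bounded generation theorem in
$SL_2(\ZZ/Q\ZZ)$ for arbitrary $Q$, and Section 4 deduces uniform expansion
from it. Section 5 constructs and analyzes the random walk. Section 6 combines
these results to prove Theorems A, B and C.

\section{Homogeneous spaces of rank two groups}

In this section we identify each block with a product of projective lines, and
record the standard facts about measure hyperfiniteness that we need.

\subsection*{Completions and blocks}

For a subgroup $A$ of $\QQ$ or $\QQ^2$, put $A_p=A\otimes\ZZ_p$. The map
$A\mapsto(A_p)_p$ is a bijection from $R(2)$ onto the families of
$\ZZ_p$-submodules which span $\QQ_p^2$ and contain $\ZZ_p^2$ for almost all
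$p$; see \cite[\S93]{fuchs}. So the action of $GL_2(\QQ)$ on $R(2)$ extends to a
Borel action of $GL_2(\mathbb A_f)$, where $\mathbb A_f$ is the ring of finite
adeles. Two groups are commensurable iff their completions are commensurable
for all $p$ and equal for almost all $p$. Let
$K=SL_2(\widehat\ZZ)=\prod_pSL_2(\ZZ_p)$.

\begin{lem}\label{lem_blocks}
Let $0\neq I\leq O\leq\QQ$ have types $\ti,\tO$, and let $p^{r_p}$ be the order
of the $p$-primary part of $O/I$, where $0\le r_p\leq\infty$.
\begin{enumerate}
\item $\Omega(I,O)$ is the $K$-orbit of $O\oplus I$. As a $K$-space it is
$\prod_p\mathbb P^1(\ZZ_p/p^{r_p}\ZZ_p)$, where $p^\infty\ZZ_p=0$. It is
infinite iff $\ti<\tO$.
\item $\Omega(I,O)$ meets every isomorphism class in $R_{\ti,\tO}$.
\end{enumerate}
\end{lem}

\begin{proof}
The groups $I(A)$ and $O(A)$ can be computed one prime at a time, and they are
unchanged by $GL_2(\widehat\ZZ)$. Each $A_p$ is a lattice, or the sum of a line
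and a lattice, or all of $\QQ_p^2$. In each case some element of $SL_2(\ZZ_p)$
carries it to $O(A)_p\oplus I(A)_p$. The stabilizer of $O_p\oplus I_p$ in
$SL_2(\ZZ_p)$ consists of the matrices with lower left entry in
$p^{r_p}\ZZ_p$. Also, $O/I$ is finite iff $I\cong O$. This proves (a).

If $I'\cong I$ and $O'\cong O$, a rational diagonal matrix carries $O\oplus I$
to $O'\oplus I'$. So $R_{\ti,\tO}$ lies in one orbit of
$GL_2(\mathbb A_f)=GL_2(\QQ)GL_2(\widehat\ZZ)$, which gives (b).
\end{proof}

Since $SL_2(\ZZ)$ is dense in $K$, it acts ergodically on each block with
respect to the Haar measure.

\subsection*{Measure hyperfiniteness}

Measure hyperfiniteness passes to subrelations and downwards under $\leq_M$.
It is preserved by increasing unions (Dye--Krieger). It holds for $E$ if it
holds on each of countably many Borel sets covering the space. By ergodic
decomposition, it also holds for $E$ if it holds on each fiber of an
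$E$-invariant Borel function. For these facts see \cite{KM} and
\cite[Part~1]{CM}.

\begin{lem}\label{lem_hjorth}
If a Borel set $\cC\subset R(2)$ is not negligible, then isomorphism on $\cC$
is not measure hyperfinite.
\end{lem}

\begin{proof}
Let $\cC$ have positive measure in an infinite block $\Omega$, and let
$g\in SL_2(\ZZ)$, $g\neq\pm1$. Then $g$ fixes at most two points of each
$\mathbb P^1(\ZZ_p)$, and at most two points of $\mathbb P^1(\FF_p)$ for large
$p$. Either some $r_p$ is infinite or infinitely many $r_p$ are positive, so
the fixed set of $g$ in $\Omega$ is null. Thus the nonamenable group
$PSL_2(\ZZ)$ acts essentially freely and ergodically, preserving a probability
measure. Its orbit relation is therefore not hyperfinite on any set of
positive measure, and it is contained in $\cong$.
\end{proof}

\begin{lem}\label{lem_oneblock}
If isomorphism is measure hyperfinite on $\cC\cap\Omega$ for every block
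$\Omega$, then it is measure hyperfinite on the Borel set $\cC$.
\end{lem}

\begin{proof}
Isomorphism on $\cC$ is the increasing union of the relations $E_n$ induced on
$\cC$ by $GL_2(\ZZ[1/n!])$. The Borel function
$A\mapsto(I(A)_p,O(A)_p)_{p>n}$ is $E_n$-invariant, and each of its fibers is
covered by countably many blocks. Now apply the facts above.
\end{proof}

\section{Bounded generation modulo an arbitrary integer}

In this section we show that a subset of $SL_2(\ZZ/Q\ZZ)$ which avoids
hypersurfaces modulo all divisors of $Q$ generates most of the group in a
bounded number of steps. The division of $Q$ according to the size of its
exponents, and the use of non-splitting in Lemma~\ref{lem_lift}, come from
Bourgain and Varj\'u \cite{BV}. Their theorem concerns one fixed random walk,
whereas we need a statement whose only hypothesis is non-concentration.

Write $\Gamma=SL_2(\ZZ)$ and $G_q=SL_2(\ZZ/q\ZZ)=\Gamma/\Gamma(q)$. We often
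identify a subset of $G_Q$ with its preimage in $\Gamma$. A \emph{symmetric} set
is closed under inverses and contains $1$, and $A^C$ is the set of products of
$C$ elements of $A$. Let $\fg_q\cong(\ZZ/q\ZZ)^3$ be the module of $2\times2$
matrices of trace zero over $\ZZ/q\ZZ$. If $t\mid e$, then $1+eX\mapsto X$
induces an injective homomorphism
\begin{equation}\label{eqn_layer}
\Gamma(e)/\Gamma(et)\longrightarrow\fg_t,
\end{equation}
which turns conjugation by $g$ into $\Ad(g)$.

We work along a sequence of moduli $Q\to\infty$, and our assertions are meant
for all large $Q$ in the sequence. We write $X\lessapprox Y$ if
$X\leq Q^{o(1)}Y$, uniformly in the other variables. For instance, the number
of divisors of $Q$ is $\lessapprox1$. The letter $C$ denotes a number which is
independent of $Q$ and may change from line to line.

Let $\cP$ be the group of polynomials of degree at most $6$ in
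$\ZZ[a,b,c,d]/(ad-bc-1)$, viewed as functions on $SL_2$. The $140$ monomials of
degree at most $6$ not divisible by $ad$ form a basis of $\cP$, and they
remain independent modulo every prime. Call $P\in\cP$ \emph{primitive modulo
$q$} if it is nonzero modulo each prime factor of $q$.

\begin{defn}
Let $0<\kappa<1$. A sequence of probability measures $\sigma$ on the groups
$G_Q$ is \emph{$\kappa$-diffuse} if
\[\sigma\{g:P(g)\equiv0\bmod q\}\lessapprox q^{-\kappa}\]
for all $q\mid Q$ and all $P\in\cP$ which are primitive modulo $q$.
\end{defn}

Translations by $\Gamma$ act on $\cP$ by automorphisms. So diffuseness
survives translation and convolution with any probability measure. It also
survives conditioning on a set of measure $\gtrapprox1$.

\begin{thm}\label{thm_generation}
Suppose that $A\subset G_Q$ is symmetric and carries a $\kappa$-diffuse measure
$\sigma$. Then for every $\eps>0$ there is $C$ such that
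$|A^C|\geq Q^{-\eps}|G_Q|$.
\end{thm}

We shall use three published results.

\begin{thm}[Bourgain {\cite[Theorem 1]{bourgain}}]\label{thm_bourgain}
For $0<\delta_1,\delta_2<1$ there are $\eps,\delta_3>0$ with the following
property. Let $Q$ be large and let $T\subset\ZZ/Q\ZZ$ satisfy
$|T|<Q^{1-\delta_1}$. Suppose that $T$ meets more than $q^{\delta_2}$ classes
modulo $q$ whenever $q\mid Q$ and $q>Q^\eps$. Then
$|T+T|+|T\cdot T|>Q^{\delta_3}|T|$.
\end{thm}

\begin{thm}[Varj\'u {\cite[Proposition 14]{varju}}]\label{thm_varju}
There is an absolute constant $p_0\geq7$ such that for every $\eps>0$ there are
$c,\delta>0$ with the following property. Let $r$ be squarefree with all prime
factors at least $p_0$. Let $S\subset G_r$ be symmetric with
$|S|<|G_r|^{1-\eps}$, and suppose that
$|S\cap gH|<[G_r:H]^{-\eps}|G_r|^\delta|S|$ for every coset $gH$ of a proper
subgroup. Then $|S^3|\geq c|S|^{1+\delta}$.
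\end{thm}

This is the case of Varj\'u's theorem in which the factors are the groups
$SL_2(\FF_p)$. It rests on Helfgott's theorem \cite{helfgott}; see also
\cite{BGS}.

\begin{thm}[Homomorphism testing \cite{BCLR}]\label{thm_blr}
Let $\psi$ be a map between finite groups such that
$\psi(xy)=\psi(x)\psi(y)$ for more than $9/10$ of all pairs. Then $\psi$ agrees
with a homomorphism on at least $4/5$ of its domain.
\end{thm}

\subsection*{The adjoint representation}

In the next two lemmas, $A$ and $\sigma$ are as in
Theorem~\ref{thm_generation}.

\begin{lem}\label{lem_several}
Fix a nonconstant $F\in\cP^{\otimes k}$. For $q\mid Q$ and $x\in\ZZ$,
\[\sigma^{\otimes k}\{F(g_1,\ldots,g_k)\equiv x\bmod q\}\lessapprox q^{-\kappa}.\]
\end{lem}

\begin{proof}
Lift $\sigma$ to $\Gamma$. After reordering the variables, some nonconstant
monomial in $g_k$ has a nonzero coefficient $F_1(g_1,\ldots,g_{k-1})$ in $F$.
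Given $g_1,\ldots,g_{k-1}$, let $q_1$ be the greatest common divisor of $q$ and
the coefficients of $F-x$ as a polynomial in $g_k$. Then $(F-x)/q_1$ is
primitive modulo $q/q_1$, so the conditional probability of the congruence is
$\lessapprox(q/q_1)^{-\kappa}$. Since $q_1$ divides $F_1(g_1,\ldots,g_{k-1})$, a
given value of $q_1$ has probability $\lessapprox q_1^{-\kappa}$. This holds by
induction if $F_1$ is nonconstant, and trivially otherwise. Now sum over
$q_1\mid q$.
\end{proof}

\begin{lem}\label{lem_ring}
For every $\zeta>0$ there are $C$ and a positive integer $f\leq Q^\zeta$ such
that each element of $f\operatorname{End}(\fg_Q)$ is a sum of at most $C$ terms
$\pm\Ad(g)$ with $g\in A^C$.
\end{lem}

\begin{proof}
Call a family of endomorphisms \emph{short} if its members can be written in
this way for some $C$. Sums, differences and products of short families are
short.

We first find many short scalars. Over $\mathbb C$, the identity
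$g+g^{-1}=\tr g$ gives
\[D_g:=\Ad(g)-\Ad(g^{-1})=\ad(Y_g),\qquad Y_g=\tfrac12(g^2-g^{-2}).\]
The map $(Y_1,Y_2,Y_3)\mapsto\sum_{\pi\in S_3}\sgn(\pi)\ad Y_{\pi1}\ad
Y_{\pi2}\ad Y_{\pi3}$ is alternating and trilinear on $\mathfrak{sl}_2$. So it
is the determinant times a fixed endomorphism, which is scalar by Schur's
lemma. The scalar is nonzero, since the trace of the sum is three times the
Killing form of $[Y_1,Y_2]$ and $Y_3$. Hence
\[\sum_{\pi\in S_3}\sgn(\pi)D_{g_{\pi1}}D_{g_{\pi2}}D_{g_{\pi3}}
=\Delta(g_1,g_2,g_3)\cdot1\]
for some $\Delta\in\cP^{\otimes3}$. It is nonconstant, because the $Y_g$ span
$\mathfrak{sl}_2$ and $Y_g=0$ for $g=1$.

The set $T=\{0,1\}\cup\Delta(A,A,A)\subset\ZZ/Q\ZZ$ is thus short. By
Lemma~\ref{lem_several} it meets $\gtrapprox q^\kappa$ classes modulo each
$q\mid Q$. Put $\xi=\zeta/9$, and repeatedly replace $T$ by
$(T+T)\cup(T\cdot T)$. By Theorem~\ref{thm_bourgain}, after boundedly many
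steps we have a short set $U$ with $|U|\geq Q^{1-\xi}$.

Next we find a short ideal, by a standard argument (compare \cite{TZ}). Let
$d$ be the largest divisor of $Q$ such that some class $u+d\ZZ$, with $u\in U$,
contains at least $d^{-3/4}|U|$ points of $U$. The class has $Q/d$ elements,
so $d\leq Q^{4\xi}$. Let $y,y'$ be independent and uniform in
$\{y\in\ZZ/(Q/d)\ZZ:u+dy\in U\}$. For $1<e\mid Q/d$, maximality shows that $y$
lies in any given class modulo $e$ with probability at most $e^{-3/4}$. By
Cauchy--Schwarz and Parseval, an additive character $\chi$ of order $e$
therefore satisfies
\[|\mathbb E\,\chi(yy')|\leq e^{1/2}e^{-3/4}=e^{-1/4}.\]
There are at most $e$ such characters, and $\sum_{e\geq2}e\cdot e^{-12/4}<1$.
By Fourier inversion, every residue modulo $Q/d$ is a sum of twelve products
$yy'$. Since $dy\in U-U$, the ideal generated by $d^2$ is short.

Finally, let $F(g_1,\ldots,g_9)$ be the determinant of the nine vectors
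$\Ad(g_i)\in\ZZ^9$. It is nonconstant by Burnside's theorem. By
Lemma~\ref{lem_several} there are $g_i\in A$ with
$\gcd(F(g_1,\ldots,g_9),Q)\leq Q^\xi$. The span of the $\Ad(g_i)$ over
$\ZZ/Q\ZZ$ contains this divisor times $\operatorname{End}(\fg_Q)$. So we may
take $f$ to be this divisor times $d^2$.
\end{proof}

\subsection*{Bounded powers of squarefree moduli}

In the next two lemmas, $r$ is squarefree with all prime factors at least
$p_0$. The \emph{level} of a representation is the least $q$ such that it
factors through $G_q$.

\begin{lem}\label{lem_squarefree}
For $\kappa,\eta\in(0,1)$ there are $\delta>0$ and $C$ such that the following
holds for large $r$. Suppose that a symmetric set $B\subset G_r$ meets at least
$r^{-\delta}[G_r:H]^\kappa$ left cosets of every subgroup $H$. Then $B^C$ maps
onto $G_{r'}$ for some $r'\mid r$ with $r/r'\leq r^\eta$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm_varju} with $\eps=\min(\kappa,\eta/12)$ to obtain
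$\delta$, which we may take smaller than $\kappa$. Note that
$r^2<|G_r|<r^3$. Let $S\supset B$ be symmetric with $|S|<|G_r|^{1-\eps}$.
Taking $H=1$ gives $|S|\geq r^\kappa$. If $s\in S$ runs over distinct left
cosets of $gHg^{-1}$, the sets $s(S\cap gH)$ are disjoint. Hence
\[|S\cap gH|\leq r^\delta[G_r:H]^{-\kappa}|S^3|.\]
So either $|S^3|\geq r^\delta|S|$, or Theorem~\ref{thm_varju} applies and
$|S^3|\geq cr^{\kappa\delta}|S|$. After boundedly many triplings of $B$ we
obtain $S=B^C$ with $|S|\geq r^{-3\eps}|G_r|$.

Let $d$ be the largest divisor of $r$ such that some fiber of $G_r\to G_d$
contains at least $d^{1/4}|S|/|G_d|$ points of $S$. Then
$d\leq r^{12\eps}\leq r^\eta$. Put $r'=r/d$, and let $\nu$ be the image in
$G_{r'}$ of the uniform measure on these points. For $1<e\mid r'$, the image of
$\nu$ in $G_e$ has density at most $e^{1/4}$ with respect to the uniform
measure. By Plancherel's formula,
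\[\sum_{\rho\text{ irreducible of level }e}\dim\rho\,\|\rho(\nu)\|_{HS}^2\leq e^{1/4}.\]
Each such $\rho$ has dimension at least $\prod_{p\mid e}(p-1)/2\geq e^{1/2}$,
so $\|\rho(\nu)\|\leq e^{-1/8}$. In the Fourier expansion of the density of
$\nu^{*20}$, the terms of level $e$ thus contribute at most
$e^{1/4-18/8}=e^{-2}$ in absolute value. The trivial term is $1$, so this
density is everywhere positive. Hence $S^{20}$ maps onto $G_{r'}$.
\end{proof}

\begin{lem}\label{lem_lift}
For $L\geq1$ and $\eta>0$ there is $C$ such that the following holds. If a
symmetric set $B\subset\Gamma$ maps onto $G_r$, then $B^C$ maps onto $G_{s^L}$
for some $s\mid r$ with $r/s\leq r^\eta$.
\end{lem}

\begin{proof}
Let $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and
$n(t)=1+tE$. For $p\geq5$ and any integer matrix $X$, we have
$(n(1)+pX)^p\equiv1+pE\bmod p^2$. So $G_{p^2}\to G_p$ does not split.

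Choose a section $\psi:G_r\to B$. For random $x,y\in G_r$, the element
$\psi(x)\psi(y)\psi(xy)^{-1}$ lies in $B^3\cap\Gamma(r)$. For each $p\mid r$ it
is nontrivial modulo $p^2$ with probability at least $1/10$. Otherwise
Theorem~\ref{thm_blr} would give a homomorphism $G_r\to G_{p^2}$ which lifts
the projection to $G_p$ at more than half of the points, and hence at all
points. This would be a splitting.

Take $k$ independent samples, where $(9/10)^k\leq\eta$. Let $s$ be the product
of the primes $p\mid r$ for which some sample is nontrivial modulo $p^2$. The
expectation of $\log(r/s)$ is at most $\eta\log r$, so we may fix samples with
$r/s\leq r^\eta$. Let $X_1,\ldots,X_k\in\fg_s$ be their images under
\eqref{eqn_layer}, with $e=t=s$.

Suppose that $0\neq X\in\fg_p$. After conjugation, its lower left entry $c$ is
nonzero, and
\[\Ad(n(t+1))X-\Ad(n(t))X-\Ad(n(1))X+X=-2tcE.\]
Three conjugates of $E$ span $\fg_p$. So every element of $\fg_p$ is a sum of
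six terms $\Ad(h)X-\Ad(h')X$ with $h,h'\in G_p$. We can choose $h,h'$
independently at different primes, and lift them to $B$. It follows that
$B^C\cap\Gamma(s)$ maps onto $\fg_s$.

Under \eqref{eqn_layer}, the commutator map
$\Gamma(s)\times\Gamma(s^i)\to\Gamma(s^{i+1})$ induces the Lie bracket on
$\fg_s$. Every element of $\fg_s$ is a sum of three brackets. By induction, a
bounded power of $B$ covers $\Gamma(s^i)/\Gamma(s^{i+1})$ for each $i<L$, and
the lemma follows.
\end{proof}

\subsection*{General moduli}

\begin{proof}[Proof of Theorem~\ref{thm_generation}]
It suffices to prove the bound with $O(\eps)$ in place of $\eps$. Write
$Q=\prod p^{m_p}$. Fix integers $L_0<L_1<\cdots$, with
$L_0\geq\max(4,1/\kappa\eps)$, each sufficiently large in terms of
$\kappa$, $\eps$ and its predecessor. Among the first $\lceil1/\eps\rceil$ pairs
of consecutive terms there is a pair $L<L'$ with
$\prod_{L<m_p\leq L'}p^{m_p}\leq Q^\eps$. Put
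\[Q_1=\prod_{m_p>L'}p^{m_p},\qquad
Q_2=\prod_{m_p\leq L,\ p\geq p_0}p^{m_p},\qquad
t_0=\prod_{p\mid Q_1}p^{\lceil m_p/L'\rceil}.\]
Then $Q/Q_1Q_2\leq Q^{2\eps}$, $t_0\leq Q^{2/L'}$, and
$t_0^2\mid Q_1\mid t_0^{L'}$.

Condition $\sigma$ on its heaviest coset of $\Gamma(t_0^2)$, which has measure
at least $t_0^{-6}$, and translate by an element of $A$. We obtain a
probability measure $\sigma'$ on $B=A^2\cap\Gamma(t_0^2)$ such that
\begin{equation}\label{eqn_conditioned}
\sigma'\{P\equiv0\bmod q\}\leq Q^{13/L'}q^{-\kappa}
\end{equation}
whenever $q\mid Q$ and $P$ is primitive modulo $q$.

\begin{claim}[a]
The image of $A^C$ in $G_{Q_1}$ has at least $Q^{-O(\eps)}|G_{Q_1}|$ elements.
\end{claim}

By \eqref{eqn_conditioned}, there is $g\in B$ whose upper right entry $b$
satisfies $u:=\gcd(b,Q)\leq Q^{14/\kappa L'}\le Q^{14\eps}$. Take
$f\leq Q^{\eps/L'}$ from Lemma~\ref{lem_ring}. Call $p\mid Q_1$ \emph{good} if
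$v_p(u)<m_p$ and $v_p(f)\leq v_p(t_0)$. Let $Q_1'$ and $t$ be the parts of $Q_1$
and $t_0$ supported on good primes. Then $Q_1/Q_1'\leq uf^{L'}\leq Q^{15\eps}$.

Let $e$ be a multiple of $t^2$ with the same prime factors as $t$. Say that an
element of $\Gamma$ has \emph{depth $e$} if it equals $1+eX$ with $X$ integral
and nonzero modulo each prime factor of $t$. Suppose that $h\in A^C$ has depth
$e$. Under the map $\Gamma(e)\to\fg_{t^2}$ of \eqref{eqn_layer}, the element
$ah^{\pm1}a^{-1}$ goes to $\pm\Ad(a)X$. By Lemma~\ref{lem_ring}, bounded products
of such elements, with $a\in A^C$, cover
$f\operatorname{End}(\fg_{t^2})X=f\fg_{t^2}\supset t\fg_{t^2}$. So, for a larger
$C$,
\[\Gamma(et)\subset A^C\,\Gamma(et^2).\]
In particular $A^C$ contains an element congruent to $n(et)$ modulo $et^2$.
This element has depth $et$, and we can repeat the argument.

Our element $g$ has some depth $e$ with $t^2\mid e\mid u$. Starting from $g$
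and repeating $L'$ times gives $\Gamma(et)\subset A^C\Gamma(Q_1')$. Since
$et\leq Q^{16\eps}$, Claim (a) follows.

\begin{claim}[b]
The set $A^C\cap\Gamma(Q_1)$ maps onto $G_{Q_2'}$ for some $Q_2'\mid Q_2$ with
$Q_2/Q_2'\leq Q^{2\eps}$.
\end{claim}

Let $r$ be the product of the primes dividing $Q_2$. If $r\leq Q^{\eps/L}$, take
$Q_2'=1$. So suppose that $r>Q^{\eps/L}$.

Each proper subgroup of $G_p$ is annihilated by a nonzero element of
$\cP/p\cP$. Indeed, by Dickson's classification, it has order at most $120$ or
it has a subgroup of index at most $2$ which is triangularizable over
$\overline{\FF}_p$. In the first case we use that $\cP$ has rank $140$. In the
second, a product of two linear forms will do.

Now let $H\leq G_r$, and let $q$ be the product of the primes $p\mid r$ at which
$H$ does not map onto $G_p$. By Goursat's lemma $H$ maps onto $G_{r/q}$, so
$[G_r:H]\leq q^3$. By the last paragraph and the Chinese remainder theorem,
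each coset of $H$ is annihilated modulo $q$ by a primitive polynomial. So by
\eqref{eqn_conditioned}, the number of cosets of $H$ met by $B$ is at least
\[Q^{-13/L'}[G_r:H]^{\kappa/3}\geq r^{-13L/\eps L'}[G_r:H]^{\kappa/3}.\]
As $L'$ is large in terms of $L$, Lemma~\ref{lem_squarefree} applies with
$\eta=\eps/L$. Thus $B^C\subset\Gamma(t_0)$ maps onto $G_{r'}$, where
$r/r'\leq r^\eta$.

Every element of $G_p$ is a product of four elementary matrices, and for
$p\geq5$ each of these is a commutator. So every element of $G_{r'}$ is a
product of four commutators. Also $[\Gamma(q),\Gamma(q)]\subset\Gamma(q^2)$ for
all $q$. Using these two facts boundedly many times, we see that
$A^C\cap\Gamma(t_0^{L'})$, and hence $A^C\cap\Gamma(Q_1)$, maps onto $G_{r'}$.
By Lemma~\ref{lem_lift}, a bounded power of the latter set maps onto $G_{s^L}$,
where $r/s\leq r^{2\eta}$. Claim (b) follows, with $Q_2'=\gcd(Q_2,s^L)$.

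The product of the sets in the two claims has at least
$Q^{-O(\eps)}|G_{Q_1}||G_{Q_2'}|$ elements modulo $Q_1Q_2'$. Since
$Q/Q_1Q_2'\leq Q^{4\eps}$, the theorem is proved.
\end{proof}

\section{A uniform expansion theorem}

In this section we combine Theorem~\ref{thm_generation} with the method of
Bourgain and Gamburd \cite{BG}. Fix $N\geq1$ and put
\[\Lambda=SL_2(\ZZ[1/N]),\qquad K_N=\prod_{p\nmid N}SL_2(\ZZ_p),\]
with $\Lambda$ embedded diagonally in $K_N$. If $a$ is the least common
denominator of the entries of $g\in\Lambda$, the \emph{height} of $g$ is the
maximum of $a$ and the Euclidean operator norm of $ag$. Height is
submultiplicative and invariant under inversion. We write $\lambda$ for the
regular representation of any countable group.

\begin{thm}\label{thm_expansion}
For every $\alpha>0$ there is $c>0$ with the following property. Let $T\geq2$,
and let $\theta$ be a symmetric probability measure on the elements of
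$\Lambda$ of height at most $T$, with $\|\lambda(\theta)\|\leq T^{-\alpha}$. Then
\[\|\rho(\theta)\|\leq T^{-c}\]
for all but finitely many irreducible unitary representations $\rho$ of $K_N$.
\end{thm}

The finite exceptional set may depend on $\theta$. What matters is that $c$
does not. We begin with a probabilistic form of escape from subvarieties, in
the spirit of \cite{EMO}.

\begin{lem}\label{lem_escape}
There is an absolute constant $C$ such that for every symmetric probability
measure $\theta$ on $\Lambda$, every nonzero $P\in\cP$ and every $l\geq0$,
\[\theta^{*4l}\{P=0\}\leq C\|\lambda(\theta)\|^{l/4}.\]
\end{lem}

\begin{proof}
Put $b=\|\lambda(\theta)\|$. If $H\leq\Lambda$ is amenable, then
$\ell^2(\Lambda/H)$ is weakly contained in $\lambda$. So every left or right
coset of $H$ has $\theta^{*l}$-measure at most $b^l$. In particular this holds
for points.

Let $V\subsetneq SL_2(\mathbb C)$ be an irreducible subvariety. The group
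$H=\{h\in\Lambda:hV=V\}$ is not Zariski dense, so it is virtually solvable.
For independent $g,g',y$ with law $\theta^{*l}$, Cauchy--Schwarz gives
\[\theta^{*2l}(V)^2\leq\Pr(y\in g^{-1}V\cap g'^{-1}V)
\leq b^l+\sup_{V'\neq V''}\theta^{*l}(V'\cap V''),\]
where $V',V''$ range over left translates of $V$. The term $b^l$ accounts for
the event $g'\in Hg$. By B\'ezout's theorem, the number and the degrees of the
components of $V'\cap V''$ are bounded in terms of $\deg V$. They have smaller
dimension than $V$. Hence curves of bounded degree have $\theta^{*2l}$-measure
$O(b^{l/2})$, and surfaces of bounded degree have $\theta^{*4l}$-measure
$O(b^{l/4})$.
\end{proof}

\begin{lem}\label{lem_dimension}
An irreducible representation $\rho$ of $K_N$ of level $Q$ has dimension at
least $Q^{1/2-o(1)}$.
\end{lem}

\begin{proof}
Let $e$ be the order of $\rho(n(1))$. As $\rho$ is a tensor product over primes,
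$\rho(n(1))$ has an eigenvalue of order exactly $e$. Diagonal matrices
conjugate $n(1)$ to $n(u^2)$ for every unit $u$. So $\dim\rho$ is at least the
number of squares in $(\ZZ/e\ZZ)^\times$, which is $e^{1-o(1)}$.

It remains to see that $Q\mid e^2$. The kernel of $\rho$ contains the upper and
lower elementary matrices of $SL_2(\ZZ_p)$ with off-diagonal entry in
$e\ZZ_p$. If $p\nmid e$, these generate $SL_2(\ZZ_p)$. If $p\mid e$ and
$x,y\in e\ZZ_p$, the lower-diagonal-upper factorization of $n(x)n(y)^T$ shows
that the kernel contains the diagonal matrix with entries $(1+xy)^{\pm1}$. The
same factorization then shows that it contains every matrix congruent to $1$
modulo $e^2$.
\end{proof}

We also need the weighted Balog--Szemer\'edi--Gowers theorem.

\begin{thm}[{\cite[Lemma 1.4.1]{tao}}]\label{thm_bsg}
There is an absolute constant $C$ with the following property. Let $M\geq2$,
and let $\tau$ be a symmetric probability measure on a finite group with
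$\|\tau*\tau\|_2\geq\|\tau\|_2/M$. Then there are a symmetric set $H$ and an
element $x$ such that $H^2$ is covered by $M^C$ left translates of $H$,
$|H|\leq M^C\|\tau\|_2^{-2}$, and $\tau(xH)\geq M^{-C}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm_expansion}]
We may assume $\alpha\le1$. If the theorem fails, then for each $j$ there are
$\theta,T$ as in the statement such that $\|\rho(\theta)\|>T^{-1/j}$ for
infinitely many $\rho$. Choose such a $\rho$ whose level $Q$ is at least $T^j$.
We use the conventions of Section 3 along this sequence, so $T\lessapprox1$.
Let $l=\lceil\log Q/\log T\rceil$, and let $\sigma$ be the image of
$\theta^{*l}$ in $G_Q$. Since $\rho(\theta)$ is self-adjoint,
$\|\rho(\sigma)\|\geq Q^{-2/j}$.

\begin{claim}
The measures $\sigma$ are $\kappa$-diffuse for some $\kappa>0$.
\end{claim}

Let $P$ be primitive modulo $q\mid Q$. Put
$k=\lfloor\log q/(C_0\log T)\rfloor$, where $C_0$ is a large absolute constant,
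and suppose that $k\geq1$. Let $Z$ be the set of $g\in\Lambda$ of height at most
$T^{4k}$ with $P(g)\equiv0\bmod q$. To $g\in Z$, with denominator $a$, attach the
vector of values at $g$ of the $140$ basic monomials, multiplied by $a^6$. This
is an integer vector with entries of size at most $T^{24k}$.

The determinant of any $140$ of these vectors is divisible by $q$, because $P$
is primitive. Its size is at most $140!\,T^{3360k}<q$, so it is zero. Therefore
$Z$ lies in the zero set of a nonzero element of $\cP$. By
Lemma~\ref{lem_escape},
\[\theta^{*4k}\{P\equiv0\bmod q\}\leq CT^{-\alpha k/4}\lessapprox q^{-\alpha/4C_0}.\]
This is trivially true for $k=0$ as well. Finally $4k\leq l$, so $\theta^{*l}$
is an average of translates of $\theta^{*4k}$. This proves the claim.

Choose integers $J\to\infty$ with $2^J=o(j)$. The norms $\|\sigma^{*2^i}\|_2$
lie between $Q^{-3/2}$ and $1$. So for some $i<J$, the measure
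$\tau=\sigma^{*2^i}$ satisfies $\|\tau*\tau\|_2\gtrapprox\|\tau\|_2$. It is
$\kappa$-diffuse, and $\|\rho(\tau)\|\gtrapprox1$.

Take $H$ and $x$ from Theorem~\ref{thm_bsg}. Conditioning $\tau$ on $xH$ and
translating gives a $\kappa$-diffuse measure on $H$. By
Theorem~\ref{thm_generation},
\[Q^{-1/4}|G_Q|\leq|H^C|\lessapprox|H|\lessapprox\|\tau\|_2^{-2}.\]
Plancherel's formula and Lemma~\ref{lem_dimension} now give
\[1\lessapprox\|\rho(\tau)\|^2\leq\frac{|G_Q|\,\|\tau\|_2^2}{\dim\rho}
\lessapprox Q^{-1/4},\]
which is absurd.
\end{proof}

\section{Random walks on a block}

In this section we fix a block $\Omega=\Omega(I,O)$. We show that a failure of
measure hyperfiniteness in $\Omega$ produces a nonamenable reversible walk. We
then show that every reversible walk is almost independent of its starting
point.

\begin{defn}
Let $S\subset GL_2(\QQ)$ be a finite symmetric set. A \emph{reversible walk}
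with steps in $S$ consists of a Borel probability measure $\mu$ on $\Omega$ and
a Borel function $\omega:\Omega\times S\to[0,1]$ such that:
\begin{itemize}
\item $\sum_s\omega(x,s)=1$, and $\omega(x,s)=0$ unless $sx\in\Omega$;
\item each $s\in S$ carries the measure $\omega(\cdot,s)\mu$ to
$\omega(\cdot,s^{-1})\mu$.
\end{itemize}
\end{defn}

To run the walk, choose $x_0$ with law $\mu$, choose $s_i$ with law
$\omega(x_{i-1},\cdot)$, and put $x_i=s_ix_{i-1}$. Let $g_i=s_i\cdots s_1$, and
let $\theta_n$ be the law of $g_n$. For a word $w=(s_1,\ldots,s_n)$, put
\[\omega(x,w)=\prod_{i=1}^n\omega(g_{i-1}x,s_i),\qquad
\bar\omega(w)=\int\omega(x,w)\,d\mu(x),\]
where the product is zero if the path leaves $\Omega$. Let
$\check w=(s_n^{-1},\ldots,s_1^{-1})$. By reversibility each $x_i$ has law $\mu$,
and $(x_n,\check w)$ has the same law as $(x_0,w)$. In particular
$\bar\omega(\check w)=\bar\omega(w)$.

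\subsection*{A nonamenable walk}

We use the isoperimetric criterion of Kaimanovich \cite{kaimanovich} and Elek
\cite{elek}, in the form given in \cite{CGMT}. Suppose that the connectedness
relation of a locally finite Borel graph is not hyperfinite on any
$\nu$-conull set, where $\nu$ is a finite quasi-invariant measure. Then there
are $h>0$ and a Borel set $D'$ of positive measure such that
$\nu(\partial W)\geq h\nu(W)$ for every Borel $W\subset D'$ whose induced graph
has finite components. Here $\partial W$ is the set of points of
$D'\setminus W$ adjacent to $W$.

\begin{lem}\label{lem_walk}
Suppose that isomorphism on the Borel set $D\subset\Omega$ is not measure
hyperfinite. Then there are $0<\beta<1$ and a reversible walk with $\mu(D)=1$
and $\|\lambda(\theta_n)\|\leq\beta^n$ for all $n$.
\end{lem}

\begin{proof}
For finite symmetric $S$, consider the graph on $D$ which joins $x$ to $sx$ for
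$s\in S$. As $S$ grows, the connectedness relations increase to isomorphism on
$D$. So we can fix $S$ and a probability measure $\mu_0$ on $D$ such that the
connectedness relation is not hyperfinite on any $\mu_0$-conull set.

Let $\nu=\sum_{\gamma\in\langle S\rangle}a^{|\gamma|}\gamma\mu_0$, where
$|\gamma|$ is word length and $a=1/(2|S|)$. This is a finite
$\langle S\rangle$-quasi-invariant measure on $R(2)$ which dominates $\mu_0$.
Write $J_x(\gamma x)=(d\gamma^{-1}\nu/d\nu)(x)$ for its Radon--Nikodym cocycle,
viewed as a measure $J_x$ on the orbit of $x$. For $s\in S$ we have
$a\leq J_x(sx)\leq a^{-1}$.

Apply the criterion to $\nu|_D$ to obtain $D'\subset D$ and $h$, and rescale
$\nu$ so that $\nu(D')=1$. For almost every $x$, every finite subset $F$ of
$D'\cap\langle S\rangle x$ satisfies
\begin{equation}\label{eqn_isoperimetric}
J_x(\partial F)\geq hJ_x(F).
\end{equation}
Indeed, the finite sets which violate this can be divided into countably many
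Borel families, within each of which the sets $F\cup\partial F$ are disjoint
\cite[Lemma 7.3 and its proof]{KM}. If the union $W$ of one family were not
null, it would satisfy $\nu(\partial W)<h\nu(W)$.

Let $\mu=\nu|_{D'}$. For $s\neq1$, put $\omega(x,s)=\min(1,J_x(sx))/|S|$ if
$x,sx\in D'$, and $\omega(x,s)=0$ otherwise. Give the remaining probability to
$s=1$. This walk is reversible, and it crosses each edge in $D'$ with
probability at least $a/|S|$. By \eqref{eqn_isoperimetric} and Cheeger's
inequality \cite[Theorem 6.7]{LP}, there is $\beta<1$ such that for almost
every $x$ its transition operator $P_x$ on
$\ell^2(D'\cap\langle S\rangle x,J_x)$ has norm at most $\beta$.

Finally, for nonnegative $\xi\in\ell^2(\langle S\rangle)$ and
$y\in D'\cap\langle S\rangle x$, put
$\xi_x(y)=(\sum_{\gamma x=y}\xi(\gamma)^2)^{1/2}$. Then
$\int\|\xi_x\|^2\,d\nu(x)=\|\xi\|^2$. Let $\omega_n(y,g)$ be the probability that
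$g_n=g$ when $x_0=y$. Substituting $y=\gamma x$ and using Cauchy--Schwarz, we
get for nonnegative $\xi,\eta$
\begin{align*}
\langle\lambda(\theta_n)\eta,\xi\rangle
&=\sum_{\gamma,g}\eta(\gamma)\xi(g\gamma)\int_{D'}\omega_n(y,g)\,d\nu(y)\\
&\leq\int\langle\eta_x,P_x^n\xi_x\rangle\,d\nu(x)\leq\beta^n\|\eta\|\|\xi\|.
\qedhere
\end{align*}
\end{proof}

\subsection*{Almost independence of the starting point}

Now fix any reversible walk. Let $\Sigma$ be the set of primes dividing a
denominator of an element of $S$. Let $N$ be the product of those
$p\in\Sigma$ for which $I_p=\QQ_p$, and let $\Sigma_1$ consist of the other
primes in $\Sigma$. The groups in $\Omega$ are $p$-divisible for $p\mid N$, so
$K_N$ acts transitively on $\Omega$. For $q$ prime to $N$, let $K_N(q)$ be the
kernel of $K_N\to G_q$, and call its orbits in $\Omega$ the \emph{$q$-cells}.
There are at most $q^3$ of them. As $q$ runs through a sequence which is
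increasing and cofinal under divisibility, the $q$-cells generate the Borel
sets of $\Omega$. Limits in $q$ will be taken along such a sequence.

Put
\[M_n=\prod_{p\in\Sigma_1}p^{\lceil n^{3/4}\rceil}=e^{o(n)},\]
and call $g\in GL_2(\QQ)$ \emph{$n$-tame} if $M_ng$ and $M_ng^{-1}$ have entries
in $\ZZ[1/N]$.

\begin{lem}\label{lem_tame}
With probability tending to $1$, all of $g_1,\ldots,g_n$ are $n$-tame.
\end{lem}

\begin{proof}
It suffices to bound the $p$-adic norms of $g_i^{\pm1}$ for each
$p\in\Sigma_1$. Choose a Borel map $k:\Omega\to K$ with $k(x)(O\oplus I)=x$. For
$x,sx\in\Omega$, let $b(s,x)$ be the $p$-component of $k(sx)^{-1}sk(x)$. These
matrices are uniformly bounded, they stabilize $O_p\oplus I_p$, and
$b(s^{-1},sx)=b(s,x)^{-1}$. Moreover $g_i$ differs from
$b(s_i,x_{i-1})\cdots b(s_1,x_0)$ only by factors from $SL_2(\ZZ_p)$ on each
side. If $O_p\oplus I_p$ is a lattice, its stabilizer is compact and we are
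done.

Otherwise $O_p=\QQ_p\neq I_p$. Then $b(s,x)$ is upper triangular and its lower
right entry is a unit. Let $c(s,x)$ be the logarithm of the absolute value of
its upper left entry, so that $c(s^{-1},sx)=-c(s,x)$. Put
\[C_i=\sum_{j=1}^ic(s_j,x_{j-1}),\qquad d(x)=\sum_s\omega(x,s)c(s,x).\]
Multiplying out the triangular matrices shows that
$\|g_i^{\pm1}\|_p=O(\exp(3\max_{j\leq i}|C_j|))$.

To bound $C_i$ we use forward and backward martingales, as in \cite{LZ}. The
process $Z_i=C_i-\sum_{j=0}^{i-1}d(x_j)$ is a martingale with bounded
increments. Reversing the first $i$ steps shows that
$Z_i'=-C_i-\sum_{j=1}^id(x_j)$ has the same law as $Z_i$. Also
\[2C_i=Z_i-Z_i'+d(x_0)-d(x_i).\]
By Azuma's inequality and a union bound, $\max_{i\leq n}|C_i|\leq n^{2/3}$ with
probability tending to $1$. The lemma follows.
\end{proof}

Write $\|\mu\wedge\mu'\|$ for the total mass of the minimum of two measures.

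\begin{lem}\label{lem_overlap}
If $0<\eps\leq1/10$, then for all large $n$,
\[\sum_{g\text{ $n$-tame}}\theta_n(g)\,\|\mu\wedge g\mu\|\geq\tfrac12e^{-3\eps n}.\]
\end{lem}

\begin{proof}
Let $\omega'(\cdot,s)$ be $\eta/|S|$ plus $1-\eta$ times the
$\mu$-conditional expectation of $\omega(\cdot,s)$ on the $q$-cells. By
martingale convergence and dominated convergence, we can fix a small $\eta>0$
and then $q$ so that
\[\int\sum_s\omega(x,s)\log^+\frac{\omega(x,s)}{\omega'(x,s)}\,d\mu(x)\leq\eps^2.\]
On $\mu$-null cells and on $R(2)\setminus\Omega$, put $\omega'=1/|S|$. Extend
$\omega'$ to words as we did $\omega$. Then $\omega'(y,\cdot)$ is a probability
measure on the words of length $n$, for every $y\in R(2)$.

Let $w$ be the random word formed by the first $n$ steps. By stationarity and
Markov's inequality, with probability at least $1-\eps$ we have
\[\omega(x_0,w)\leq e^{\eps n}\omega'(x_0,w).\]

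Choose one point $y$ in each $qM_n^2$-cell, and let $\phi$ be the average of the
measures $\omega'(y,\cdot)$ over these points. If $g$ is $n$-tame, then
$gK_N(qM_n^2)g^{-1}\subset K_N(q)$. So if all the $g_i$ are $n$-tame and $y$
represents the cell of $x_0$, then $g_iy$ and $x_i$ lie in the same $q$-cell for
all $i$. In this case
\[\omega'(x_0,w)=\omega'(y,w)\leq(qM_n^2)^3\phi(w).\]
Finally, $w$ has law $\bar\omega$ and $\phi$ is a probability measure, so
$\phi(w)\leq e^{\eps n}\bar\omega(w)$ with probability at least
$1-e^{-\eps n}$.

Together with Lemma~\ref{lem_tame}, these three estimates show that the first
of the inequalities
\begin{equation}\label{eqn_good}
\omega(x_0,w)\leq e^{3\eps n}\bar\omega(w),\qquad
\omega(x_n,\check w)\leq e^{3\eps n}\bar\omega(w)
\end{equation}
holds with probability at least $1-\eps-o(1)$. By reversibility, so does the
second. Call the path \emph{good} if both hold and $g_n$ is $n$-tame. For large
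$n$ this has probability at least $1/2$.

Fix a word $v$ with product $g$, and define
$\nu_v(W)=\Pr(w=v,\ x_n\in W,\text{ the path is good})$. The first inequality in
\eqref{eqn_good} gives $\nu_v\leq e^{3\eps n}\bar\omega(v)\,g\mu$. The second
gives $\nu_v\leq e^{3\eps n}\bar\omega(v)\,\mu$. So $\nu_v$ has mass at most
$e^{3\eps n}\bar\omega(v)\|\mu\wedge g\mu\|$, and it vanishes unless $g$ is
$n$-tame. Summing over $v$ completes the proof.
\end{proof}

\section{The proofs of the main theorems}

Everything will follow from the case of a single block.

\begin{thm}\label{thm_null}
If $D$ is a Haar null Borel subset of a block $\Omega$, then isomorphism on $D$
is measure hyperfinite.
\end{thm}

\begin{proof}
Suppose not. Take a walk and $\beta$ from Lemma~\ref{lem_walk}. Then $\mu$ is
singular with respect to the Haar measure $m$. Let $N$ be as in Section 5, let
$\Lambda=SL_2(\ZZ[1/N])$, and let $U$ be the group of positive units of
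$\ZZ[1/N]$, viewed as scalar matrices. The group $U$ acts trivially on
$\Omega$, and $\Lambda$ acts through $K_N$. Let $\pi$ be the representation of
$K_N$ on $L^2(\Omega,m)$. Fix a small $\eps>0$, to be specified at the end, and
then a large $n$.

We first move the walk into $\Lambda$. A coset $GL_2(\ZZ[1/N])g$ is determined
by the $\ZZ[1/N]$-span of the rows of $g$. If $g$ is $n$-tame, this module lies
between $M_n\ZZ[1/N]^2$ and $M_n^{-1}\ZZ[1/N]^2$, so there are at most $M_n^8$
possibilities. Also $U\Lambda=U\times\Lambda$ has finite index in
$GL_2(\ZZ[1/N])$. Hence the $n$-tame matrices lie in $e^{o(n)}$ right cosets of
$U\Lambda$. By Lemma~\ref{lem_overlap}, there is $h$ in the support of
$\theta_n$ such that
\begin{equation}\label{eqn_coset}
\sum_{\gamma\in\Lambda}\theta'(\gamma)\,\|\mu\wedge\gamma\mu'\|\geq e^{-4\eps n},
\end{equation}
where $\theta'(\gamma)=\theta_n(U\gamma h)$ and $\mu'=(h\mu)|_\Omega$.

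In particular the mass $z$ of $\theta'$ lies between $e^{-4\eps n}$ and $1$. The
norm of a positive measure in the regular representation does not increase
under translation, restriction, or passage to a quotient with amenable kernel.
So $\|\lambda(\theta')\|\leq\beta^n$. Each element of the support of $\theta'$
has the form $gh^{-1}/\sqrt{\det(gh^{-1})}$, with $g$ a product of $n$ elements
of $S$. It therefore has height at most $e^{Cn}$, where $C\geq1$ depends only on
$S$.

Let $\check\theta'(\gamma)=\theta'(\gamma^{-1})$ and
$\theta=z^{-2}\,\theta'*\check\theta'$. This is a symmetric probability measure
on elements of height at most $T=e^{2Cn}$. If $e^{8\eps}\leq1/\beta$, then
\[\|\lambda(\theta)\|\leq e^{8\eps n}\beta^{2n}\leq\beta^n=T^{-\alpha},
\qquad\alpha=\frac{\log(1/\beta)}{2C}.\]
Let $c$ be the constant given by Theorem~\ref{thm_expansion} for this $\alpha$.
It depends on neither $\eps$ nor $n$. Each irreducible representation of $K_N$
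has finite multiplicity in $\pi$. So $\pi(\theta)$ has norm at most $T^{-c}$ on
the orthogonal complement of a finite dimensional invariant subspace.

We now use the singularity of $\mu$. Let $u_q$ be the function whose value on
each $q$-cell $W$ is $\sqrt{\mu(W)/m(W)}$, and define $u_q'$ from $\mu'$ in the
same way. Then $\|u_q\|_2=1$ and $\|u_q'\|_2\leq1$. Since $\mu$ is singular,
$u_q\to0$ almost everywhere for $m$, and hence weakly in $L^2(\Omega,m)$. By the
last paragraph,
\[\limsup_q\,\langle\pi(\theta)u_q,u_q\rangle\leq T^{-c}=e^{-2Ccn}.\]
On the other hand, $\Lambda$ permutes the $q$-cells, so for $\gamma\in\Lambda$
\[\langle\pi(\gamma)u_q',u_q\rangle=\sum_W\sqrt{\gamma\mu'(W)\,\mu(W)}
\geq\|\mu\wedge\gamma\mu'\|.\]
By \eqref{eqn_coset}, for every $q$ we get
\[\langle\pi(\theta)u_q,u_q\rangle\geq\|\pi(\theta')^*u_q\|^2
\geq\langle\pi(\theta')u_q',u_q\rangle^2\geq e^{-8\eps n}.\]
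If $\eps<Cc/4$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Since isomorphism is contained in quasi-isomorphism, (b) implies (a). By
Lemma~\ref{lem_hjorth}, (a) implies (c). Finite blocks cause no difficulty, so
Theorem~\ref{thm_null} and Lemma~\ref{lem_oneblock} show that (c) implies (a).

It remains to deduce (b) from (c). For $A\in R(2)$, define $\Phi_n(A)$ by
replacing $A_p$ with $\QQ_p^2$ whenever $p\leq n$ and $A_p$ is a lattice. The map
$\Phi_n$ is Borel, countable-to-one and $GL_2(\mathbb A_f)$-equivariant. It
sends each block onto a block. In the coordinates of Lemma~\ref{lem_blocks} it
simply forgets finitely many finite factors. Only countably many blocks are
sent to a given one. So if $\cC$ is negligible, then $\Phi_n(\cC)$ is a
negligible Borel set. By what we have just proved, the countable Borel
equivalence relation
\[A\mathrel{F_n}B\iff\Phi_n(A)\cong\Phi_n(B)\]
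is measure hyperfinite on $\cC$. Since $\Phi_{n+1}\circ\Phi_n=\Phi_{n+1}$, these
relations increase. So it is enough to show that their union contains $\sim$.

Suppose that $gA$ is commensurable with $B$. Choose $n$ such that $(gA)_p=B_p$
for all $p>n$. If $p\leq n$ and $B_p$ is not a lattice, then
$B_p=p^{j_p}(gA)_p$ for some integer $j_p$, because the two modules have the same
nonzero divisible part. Multiplying $g$ by the scalar $\prod p^{j_p}$, we obtain
$g\Phi_n(A)=\Phi_n(B)$, as required.
\end{proof}

Theorems B and C follow from the next proposition. The argument is of the kind
used by Conley and Miller \cite{CM} in their study of successors.

\begin{prop}\label{prop_absorb}
Let $E$ be isomorphism or quasi-isomorphism. If a Borel set $D$ has positive
Haar measure in an infinite block $\Omega\subset R_{\ti,\tO}$, then
$E|R_{\ti,\tO}\leq_ME|D$.
\end{prop}

\begin{proof}
We may assume that $D\subset\Omega$. By Lemma~\ref{lem_blocks}(b),
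$E|R_{\ti,\tO}\leq_BE|\Omega$, so it suffices to show $E|\Omega\leq_ME|D$.

By Lemma~\ref{lem_hjorth}, $E|D$ is not hyperfinite, and so it is not smooth.
By \cite{HKL}, $E_0\leq_BE|D$. The product of $E_0$ with equality on $2^\NN$ is
hyperfinite, so it too has a Borel reduction $f$ to $E|D$. The saturations in
$\Omega$ of the sets $f(2^\NN\times\{t\})$ are uncountably many disjoint Borel
sets. One of them, say $Z$, is Haar null, and $E_0\leq_BE|(D\cap Z)$.

Let $W$ be the saturation of $D\setminus Z$ in $\Omega$. Then
$E|W\leq_BE|(D\setminus Z)$. By ergodicity $W$ is Haar conull, so Theorem A
gives
\[E|(\Omega\setminus W)\leq_ME_0\leq_BE|(D\cap Z).\]
Both $W$ and $Z$ are invariant under $E|\Omega$. So, for any probability measure
on $\Omega$, the two reductions combine to a reduction of $E$ on a conull set to
$E|D$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $F\not\leq_ME_0$. Choose a probability measure $\nu$ such that $F$
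is not hyperfinite on any $\nu$-conull set. Let $f$ be a Borel reduction of
$F|Y$ to $E$, where $Y$ is Borel and $\nu$-conull. Since $f$ is
countable-to-one, $D=f(Y)$ is Borel and $f$ has a Borel section over $D$. So
$E|D$ is Borel bireducible with $F|Y$, and it is not measure hyperfinite.

By Theorem A, $D$ has positive Haar measure in an infinite block. This block
lies in $R_{\ti,\tO}$ for some $\ti<\tO$. Proposition~\ref{prop_absorb} now gives
$E|R_{\ti,\tO}\leq_ME|D\leq_BF$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $E$ be either relation. By Theorem A, $E|R_{\ti,\tO}\not\leq_ME_0$, and so
$E_0\leq_BE|R_{\ti,\tO}$ by \cite{HKL}. Suppose that $F\leq_ME|R_{\ti,\tO}$ and
$F\not\leq_ME_0$. In the last proof we may then take $D\subset R_{\ti,\tO}$, and
we obtain $E|R_{\ti,\tO}\leq_MF$ for the same pair of types.

Finally, let $\ti$ and $\tO$ be the types of $\ZZ_{(p)}$ and $\QQ$. The $p$-local
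groups of rank $2$ are the members of $R_{\ti,\tO}$ together with the copies of
$\ZZ_{(p)}^2$ and $\QQ^2$. Adding two classes to a countable Borel equivalence
relation with infinitely many classes does not change it up to Borel
bireducibility. This gives the last assertion.
\end{proof}

\end{document}
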